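\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Cl}{\mathrm{Cl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The factor problem for shifts of finite type]{Existence of finite-to-one factor codes and decidability of the factor problem for irreducible shifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition, in terms of dimension modules and traces, for one mixing shift of finite type to factor onto another of the same entropy. This settles the Equal Entropy Factors Conjecture: it is true whenever the target has a fixed point, and it is false in general. We then use the condition to prove that it is decidable whether one irreducible shift of finite type is a factor of another.
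\end{abstract}

\maketitle

\section{Introduction}

Factor codes on irreducible SFTs (shifts of finite type) are of two kinds. The infinite-to-one codes lower entropy and the finite-to-one codes preserve it. Much is known about the structure of a given code. For instance, Yoo \cite{Yoo} showed that every such code is a class degree one code followed by a finite-to-one code. This paper is about the question that comes before structure: given irreducible SFTs $X$ and $Y$, is there a factor code from $X$ onto $Y$ at all?

For infinite-to-one codes, Boyle \cite{B83} showed in 1983 that periodic points are the only obstruction. Krieger \cite{Kr} later treated lower entropy factors of sofic shifts.

The finite-to-one case has remained open. Let $A$ and $B$ be primitive matrices with the same spectral radius, with edge shifts $X_A,X_B$ and dimension modules $G_A,G_B$. Marcus \cite{M} proved that a factor code exists when $X_B$ is a full shift. Building on Boyle, Marcus and Trow \cite{BMT}, Ashley \cite{Ash} proved that a \emph{right closing} factor code exists exactly when $G_B$ is a quotient of $G_A$ and the periodic point condition holds. Kim and Roush \cite{KR} showed that the quotient condition is decidable. For general codes, Kitchens, Marcus and Trow \cite{KMT} proved that $G_B$ must be a quotient of a closed submodule of $G_A$.

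The Equal Entropy Factors Conjecture \cite[Section 7]{B08} asserts that this last condition, together with the periodic point condition, is sufficient. Ashley's theorem cannot simply be applied twice, because the intermediate submodule need not be the dimension module of any SFT.

Our first main result (Theorem~\ref{thm:main}) is that $X_B$ is a factor of $X_A$ if and only if $G_B$ is a quotient of a closed submodule $H\subset G_A$ such that
\[
\tr B^n=0\quad\Longrightarrow\quad \tr A^n=0\ \text{ and }\ \tr(A^n|H)=0 .
\]
The requirement on the traces of $H$ is new. It is vacuous when $X_B$ has a fixed point, so the conjecture is true in that case. In general it cannot be dropped: Theorem~\ref{thm:example} gives a counterexample to the conjecture with matrices of sizes five and three. Our second main result (Theorem~\ref{thm:decide}) is an algorithm that decides whether one irreducible SFT is a factor of another.

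The table compares the existence theorems for mixing SFTs. Each row also requires the periodic point condition.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & kind of code & exists if and only if \\
\hline
Boyle & infinite-to-one & $h(X_A)>h(X_B)$ \\
Ashley & right closing & equal entropy, $G_A\twoheadrightarrow G_B$ \\
this paper & finite-to-one & equal entropy, $G_A\supset H\twoheadrightarrow G_B$ as above \\
\hline
\end{tabular}
\end{center}

Our construction borrows several ideas. We present SFTs by polynomial matrices, as in \cite{BW}. We replace periodic orbits by other finite systems, extending the blowing up of orbits in \cite{B83}. We split the short orbits off a determinant and treat the rest as a power series, as Kim, Ormes and Roush did in \cite{KOR}. Rings of convergent integer power series like the one used here were studied by Harbater \cite{Har}. What replaces the missing intermediate SFT is a structure on the fibers of the code, which we call a frame.

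Section~\ref{sec:def} fixes notation and states the results we quote. Section~\ref{sec:obs} proves necessity and gives the counterexample. Section~\ref{sec:exist} proves sufficiency, and Section~\ref{sec:decide} proves decidability.

\section{Definitions}\label{sec:def}

Our reference for symbolic dynamics is \cite{LM}. We identify a square matrix $A$ over $\Z_+$ with its graph and write $X_A$ for the edge shift. Every mixing SFT is conjugate to some $X_A$ with $A$ primitive. A \emph{factor code} is a surjective sliding block code. Matrices act on row vectors.

Let $R=\Z[t,t^{-1}]$. For an $n\times n$ matrix $M$ over $R$, put $\coker M=R^n/R^nM$.

\begin{definition}
The \emph{dimension module} of an $n\times n$ integer matrix $A$ is $G_A=\coker(I-tA)$. Equivalently, it is the direct limit of $\Z^n$ under $A$, with $\theta=t^{-1}$ acting as the automorphism induced by $A$. A submodule $H\subset G_A$ is \emph{closed} if the abelian group $G_A/H$ is torsion free.
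\end{definition}

Conjugate edge shifts have isomorphic dimension modules. If $H\subset G_A$ is closed and $H_0$ is its preimage in $\Z^n$, then $H$ and $G_A/H$ are the dimension modules of the integer matrices by which $A$ acts on $H_0$ and $\Z^n/H_0$. For a dimension module $G$ we put
\[
\tr_nG=\sum\alpha^n,\qquad d_G(t)=\prod(1-\alpha t),
\]
where $\alpha$ runs over the eigenvalues of $\theta$ on $G\otimes\Q$. Thus $\tr_nG_A=\tr A^n$ and $d_{G_A}=\det(I-tA)$.

A square matrix $\mathsf A$ over $t\Z_+[t]$ also defines a graph. Each monomial $t^n$ in the entry $(u,v)$, counted with multiplicity, gives a path of length $n$ from $u$ to $v$ with its own interior vertices. Eliminating the interior vertices shows that the dimension module of this graph is $\coker(I-\mathsf A)$.

The \emph{periodic point condition} for $A,B$ says that $\tr B^n=0$ implies $\tr A^n=0$.

\begin{theorem}[Boyle \cite{B83}; Theorem 10.3.1 in \cite{LM}]\label{thm:boyle}
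Let $A,B$ be irreducible with $h(X_A)>h(X_B)$. Then $X_B$ is a factor of $X_A$ if and only if the periodic point condition holds.
\end{theorem}

Primitive matrices with isomorphic dimension modules are shift equivalent \cite[Sections 7.3 and 7.5]{LM}. We need Ashley's theorem only for such pairs.

\begin{theorem}[Ashley \cite{Ash}]\label{thm:ashley}
If $A$ and $A'$ are primitive and $G_A\cong G_{A'}$, then there is a right closing factor code from $X_A$ onto $X_{A'}$.
\end{theorem}

The last quoted result is used only in Section~\ref{sec:decide}. Call a function of the prime $p$ \emph{Frobenian} if one can compute a finite Galois extension of $\Q$ and a bound $p_0$ such that, for $p>p_0$, the value depends only on the Frobenius class of $p$.

\begin{theorem}[Ax and Kochen \cite{AK}, Ax \cite{Ax}; see also Chapter 30 in \cite{FJ}]\label{thm:ax}
There is an algorithm that decides, given a prime $p$ and a first-order sentence in the language of valued fields, whether the sentence holds in $\Q_p$. For each sentence, the truth value is a Frobenian function of $p$.
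\end{theorem}

\section{A trace obstruction to finite-to-one factor codes}\label{sec:obs}

\begin{definition}\label{def:adm}
A submodule $H\subset G_A$ is \emph{admissible for} $B$ if
\begin{itemize}
\item[(a)] $H$ is closed and there is a surjective module homomorphism $H\to G_B$;
\item[(b)] $\tr_nH=\tr_nG_A=0$ for every $n\ge1$ with $\tr B^n=0$.
\end{itemize}
\end{definition}

In the next lemma, part (a) is due to Kitchens, Marcus and Trow \cite{KMT}. We construct $H$ in a way that also exhibits (b).

\begin{lemma}\label{lem:nec}
Let $A,B$ be primitive with the same spectral radius $\lambda$. If $X_B$ is a factor of $X_A$, then $G_A$ has a submodule admissible for $B$.
\end{lemma}
\begin{proof}
After passing to a higher block presentation of $A$, the code is given by a graph homomorphism. Let $F_i$ be the set of vertices above the vertex $i$ of $B$. For a path $w$ from $i$ to $j$, let $A_w$ be the $F_i\times F_j$ matrix that counts the lifts of $w$. The entropies are equal, so there are no graph diamonds \cite[Theorem 8.1.16]{LM} and each $A_w$ is a $0$-$1$ matrix. Hence the set $\mathcal R$ of all rows of all $A_w$ is finite.

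Let $a,b$ be positive right eigenvectors of $A,B$. For $x\in\Z^{F_i}$ put $\varphi(x)=(x\cdot a)/b_i$, and scale $a$ so that the maximum of $\varphi$ on $\mathcal R$ is $1$. Summing over the edges $e$ that leave $i$, with terminal vertices $j(e)$, we have
\[
\varphi(x)=\sum_e\frac{b_{j(e)}}{\lambda b_i}\,\varphi(xA_e).
\]
The weights are positive and have sum $1$. So the set $\mathcal R_1=\{x\in\mathcal R:\varphi(x)=1\}$ is closed under the maps $x\mapsto xA_e$, and it meets every $\Z^{F_i}$.

Let $H_i$ be the set of integer vectors in the rational span of $\mathcal R_1\cap\Z^{F_i}$. For an edge $e$ from $i$ to $j$ we have $H_iA_e\subset H_j$ and $\varphi(xA_e)=\varphi(x)$ on $H_i$. By irreducibility the groups $\varphi(H_i)$ all equal one infinite cyclic subgroup of $\Q$, which we identify with $\Z$. Thus $H_0=\bigoplus H_i$ is an $A$-invariant direct summand, and $\varphi$ maps it onto $\bigoplus_i\Z$, intertwining $A$ with $B$. Its direct limit $H$ satisfies (a).

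If $\tr B^n=0$, then no path of length $n$ in $B$ is closed. The diagonal blocks of $A^n$ on $\bigoplus\Z^{F_i}$ and on $\bigoplus H_i$ therefore vanish, which gives (b).
\end{proof}

\begin{theorem}\label{thm:example}
The primitive matrices
\[
A=\begin{pmatrix}0&0&3&2&1\\0&0&2&3&1\\1&4&0&0&1\\0&5&0&0&1\\1&0&9&4&0\end{pmatrix},
\qquad
B=\begin{pmatrix}0&5&1\\5&0&1\\5&9&0\end{pmatrix}
\]
have spectral radius $7$ and satisfy the periodic point condition, and $G_B$ is a quotient of a closed submodule of $G_A$. However, $X_B$ is not a factor of $X_A$.
\end{theorem}
\begin{proof}
We have $\tr A=\tr B=0$ and $\tr B^n>0$ for $n\ge2$, so the periodic point condition holds. The map $\psi(x)=(x_1+x_2,\,x_3+x_4,\,x_5)$ intertwines $A$ with
\[
B'=\begin{pmatrix}0&5&1\\5&0&1\\1&13&0\end{pmatrix}.
\]
Both $B$ and $B'$ have eigenvalues $7,-2,-5$. The other eigenvalues of $A$ are $1$ and $-1$, with right eigenvectors
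\[
y_+=(2,-1,1,-2,3),\qquad y_-=(5,1,-1,3,-8).
\]
Since $x\cdot y_+=-\psi_1(x)+\psi_2(x)+3(x_1-x_4+x_5)$, the map $\psi$ takes the invariant summand $\{x\in\Z^5:x\cdot y_+=0\}$ onto $\{u\in\Z^3:u_1\equiv u_2\bmod 3\}$. In the basis $(2,-1,0)$, $(-1,2,0)$, $(0,0,1)$ of this lattice, $B'$ acts by $B$. So $G_B$ is a quotient of a closed submodule of $G_A$.

For a dimension module $G$ with eigenvalues $7,-2,-5$, choose a nonzero additive map $y:G\to\Q$ with $y\circ\theta=-5y$. It is unique up to a scalar, so the index
\[
g(G)=[\,y(G):y(\ker(\theta+5))\,]
\]
is an isomorphism invariant. For the eigenvalue $-5$, both $B$ and $B'$ have the left eigenvector $(1,-1,0)$, and their right eigenvectors are $(4,-5,5)$ and $(1,-2,5)$. Hence $g(G_B)=9$ and $g(G_{B'})=3$.

Suppose $H$ is admissible for $B$. Its eigenvalues include $7,-2,-5$ and have sum zero, which leaves two cases. In the first, $H=G_A$. The kernel of $H\to G_B$ is then the closed submodule with eigenvalues $\pm1$, so $G_B\cong G_{B'}$, which is false.

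In the second case, $H\cong G_B$ is the direct limit of $\{x\in\Z^5:x\cdot y_+=x\cdot y_-=0\}$. The right eigenvector $y=(1,1,-2,-2,5)$ of $A$ for $-5$ takes the value $-1$ on the vector $(0,1,1,0,0)$ of this lattice. It takes the value $36$ on the primitive left eigenvector $(1,11,-5,-7,0)$. So $g(H)=36\neq9$, again a contradiction. By Lemma~\ref{lem:nec} there is no factor code.
\end{proof}

\section{Existence of finite-to-one factor codes}\label{sec:exist}

By Theorem~\ref{thm:ashley}, it is enough to build \emph{some} mixing SFT that factors onto $X_B$ and has dimension module $G_A$. We will first build an extension of $X_B$ whose determinants are nearly right, and then correct it along finitely many paths. We start with the norm that measures the error.

Fix $0<r<1$. Let $\Lambda$ be the complete ring of series $f=\sum_{n\ge0}f_nt^n$ with integer coefficients and $\|f\|=\sum|f_n|r^n<\infty$. The norm of a matrix is the sum of the norms of its entries. Note that $|f_n|\le r^{-n}\|f\|$, so that $f_n=0$ when $\|f\|<r^n$. An integer polynomial with constant term $1$ and no zero in $|t|\le r$ is a unit of $\Lambda$.

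\begin{lemma}\label{lem:dense}
$\SL_n(\Z[t])$ is dense in $\SL_n(\Lambda)$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the group generated by the elementary matrices and the invertible diagonal matrices over $\Lambda$. Diagonal matrices normalize the elementary subgroup, and those of determinant $1$ lie in it. So an element of $\Gamma$ with determinant $1$ is a product of elementary matrices, and we can approximate it by truncating each factor. It remains to show that every $W\in\SL_n(\Lambda)$ lies in $\Gamma$.

A matrix over $\Lambda$ at distance less than $1$ from $I$ lies in $\Gamma$, because its leading principal submatrices are invertible and Gaussian elimination applies.

Choose $L\ge1$ with $n^2r^L/(1-r)<0.01$. Elementary matrices generate $\SL_n(\Z)$, and hence, by Gaussian elimination, $\SL_n(\Z[t]/(t^L))$. So we may assume $W\equiv I\bmod t^L$. Now allow real coefficients. The matrices $W_s(t)=W(st)$, $0\le s\le1$, form a continuous path of invertible matrices from $I$ to $W$. Subdividing the path gives $W=V_1\cdots V_m$, with $V_j\equiv I\bmod t^L$ and $\|V_j-I\|\le0.1$.

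We claim that for each $j$ we can write $V_1\cdots V_j=\gamma V$, with $\gamma\in\Gamma$, $V\equiv I\bmod t^L$ and $\|V-I\|\le0.1$. This is trivial for $j=0$. Given it for $j$, round the coefficients of $VV_{j+1}$ to the nearest integers to get a matrix $\gamma'\equiv I\bmod t^L$. Then $\|\gamma'-VV_{j+1}\|\le0.01$ and $\|\gamma'-I\|\le0.22$. So $\gamma'\in\Gamma$, and
\[
\|\gamma'^{-1}VV_{j+1}-I\|\le0.01/0.78<0.1 .
\]
This proves the claim. For $j=m$, the matrix $V=\gamma^{-1}W$ has integer coefficients and so lies in $\Gamma$.
\end{proof}

Next we describe the fibers of the extension.

\begin{definition}
A \emph{frame} is a nonempty finite set $F$ with two families $\mathcal S,\mathcal T$ of subsets, each of which covers $F$. We regard members of $\mathcal S$ as $0$-$1$ row vectors and members of $\mathcal T$ as $0$-$1$ column vectors, and we require:
\begin{enumerate}
\item $ST=1$ for all $S\in\mathcal S$ and $T\in\mathcal T$;
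\item the group $H_F$ generated by $\mathcal S$ is a direct summand of $\Z^F$, and its annihilator is generated by the differences $T-T'$.
\end{enumerate}
All $T$ restrict to the same surjection $\varphi:H_F\to\Z$. Its kernel $K_F$ is generated by the differences $S-S'$. We put $Q_F=\Z^F/H_F$.

A \emph{morphism} from $F$ to $F'$ is an $F\times F'$ matrix $N$ over $\Z_+$ such that $H_FN\subset H_{F'}$ and $\varphi(xN)=\varphi(x)$ for $x\in H_F$.
\end{definition}

Morphisms are nonzero, and products of morphisms are morphisms. This is what will make our code surjective. If $T$ belongs to $F$ and $S$ belongs to $F'$, then the rank one matrix $TS$ is a morphism. It induces the zero maps $K_F\to K_{F'}$ and $Q_F\to Q_{F'}$. A \emph{move of type} $(T,S)$ is a difference $N-TS$, where $N$ is a morphism.

For each frame we fix an \emph{adapted basis} of $\Z^F$. It consists of lifts of a basis of $Q_F$, then one member of $\mathcal S$, then a basis of $K_F$. Norms of matrices between frames are computed in these bases.

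\begin{lemma}\label{lem:moves}
For frames $F,F'$ there is a constant $C(F,F')\ge1$ such that every integer matrix $P$ with $H_FP\subset K_{F'}$ is a sum of at most $C(F,F')\|P\|$ moves.
\end{lemma}
\begin{proof}
Since $H_F$ is a direct summand, $P$ is the sum of a matrix with rows in $K_{F'}$ and a matrix whose columns annihilate $H_F$. So $P$ is a sum of matrices $u(S-S')$ and $(T-T')v$, where $u$ is a unit column vector and $v$ is a unit row vector. These matrices are moves. Indeed, if we choose $T$ containing $u$ in the first case and $S$ containing $v$ in the second, then
\[
TS'+u(S-S')=(T-u)S'+uS,\qquad T'S+(T-T')v=T'(S-v)+Tv
\]
are nonnegative, and hence are morphisms. In adapted bases the group of all $P$ is spanned by matrix units. Writing each of these and its negative as a sum of moves gives the bound.
\end{proof}

A single point is a frame, and there are two ways to make more. The \emph{sum} of frames $F_1,\dots,F_m$ is their disjoint union, with $\mathcal S=\bigcup\mathcal S_j$ and $\mathcal T=\{T_1\cup\dots\cup T_m:T_j\in\mathcal T_j\}$. It is a frame with $H=\bigoplus H_{F_j}$. The \emph{dual} of $F$ is obtained by exchanging $\mathcal S$ and $\mathcal T$. It is a frame because $\mathcal T$ generates the annihilator of the summand $K_F$, and its groups $K$ and $Q$ are dual to $Q_F$ and $K_F$ respectively. In particular, the ranks of $K_F$ and $Q_F$ can both be made large: take the sum of many copies of the dual of the sum of two points.

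A \emph{twisted frame} is a frame with a permutation $\Pi$ that preserves $\mathcal S$ and $\mathcal T$. The matrix of $\Pi$ is a morphism. We put
\[
\chi_F(t)=\bigl(\det(I-t\Pi|K_F),\ \det(I-t\Pi|Q_F)\bigr),
\]
which is a unit of the ring $\Lambda\times\Lambda$.

\begin{lemma}\label{lem:twist}
Let $\alpha_m,\beta_m$ $(m\ge1)$ be integers, almost all zero, with $\alpha_1+\beta_1\ge-1$ and $\alpha_m+\beta_m\ge0$ for $m\ge2$. Then
\[
\Bigl(\prod_m(1-t^m)^{\alpha_m},\ \prod_m(1-t^m)^{\beta_m}\Bigr)
\]
is a limit of pairs $\chi_F$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the closure of the set of pairs $(1-t,1)\chi_F$. Such a pair records the determinants on $H_F$ and $Q_F$. Sums of frames show that $\mathcal C$ is closed under products. It is closed under the substitution $t\mapsto t^m$: take the sum of $m$ copies of $F$, permute them cyclically, and apply $\Pi$ once in each round. Duality shows that it is closed under $(f,g)\mapsto((1-t)g,\,f/(1-t))$.

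Write $[\alpha,\beta]$ for $((1-t)^\alpha,(1-t)^\beta)$, so that duality sends $[\alpha,\beta]$ to $[\beta+1,\alpha-1]$. The point gives $[1,0]\in\mathcal C$. Since $(1-t^m,1)\to(1,1)$, also $[0,0]\in\mathcal C$. Dualizing, squaring and dualizing again gives $[1,-1]$, $[2,-2]$ and $[-1,1]$. Hence $[\alpha,\beta]\in\mathcal C$ whenever $\alpha+\beta\ge0$. Now substitute $t^m$ for $t$, multiply, and divide by $(1-t,1)$.
\end{proof}

The last lemma sets aside two disjoint parts of $X_B$. One will supply periodic orbits, and the other will supply paths on which to make corrections.

\begin{lemma}\label{lem:room}
Let $B$ be primitive with spectral radius $\lambda>1/r$, and let $b_n$ be the number of periodic orbits of length $n$ in $X_B$. Let $c_n=O(r^{-n})$ be positive integers and let $O_0$ be a finite set of periodic orbits. Then in some higher block presentation of $B$ there are a subshift $Z$, a primitive subgraph $D$ and a vertex $*$ such that:
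\begin{enumerate}
\item $Z$ contains $O_0$ and at least $\min(b_n,c_n)$ orbits of each length $n$;
\item $D$ has spectral radius greater than $1/r$, and $X_D\cap Z=\emptyset$;
\item any two vertices visited by $Z\cup X_D$ are joined by a path none of whose vertices is $*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Recall that a proper subshift of $X_B$ is disjoint from some mixing SFT in $X_B$ of entropy greater than $\log(1/r)$. To see this, fix a loop containing a word that does not occur in the subshift. For large $n$, concatenate freely the loops of lengths $n$ and $n+1$ that begin with this loop, and take a Markov approximation of high order.

Apply this to a periodic orbit, and add finitely many orbits to the resulting SFT, to get a proper subshift $Z$ satisfying (1). Apply it to $Z$ to get a mixing SFT $Z'$. Both have entropy less than $\log\lambda$, so some word $u$ of $X_B$ occurs in neither.

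Choose $d\ge1$ with $B^d>0$. Let $*$ be a word of length $L$ containing two occurrences of $u$ with at least $d$ symbols between them, where $L$ is so large that $Z'$ is $L$-step. In the presentation whose vertices are the $L$-blocks, $Z'=X_D$ for a primitive subgraph $D$. Any two $L$-blocks $z,z'$ of $Z\cup Z'$ can be joined to form a word $zcz'$ with $|c|=d$. Every occurrence of $u$ in this word meets $c$, so $*$ does not occur in it.
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thm:main}
Let $A,B$ be primitive matrices with the same spectral radius $\lambda$. Then $X_B$ is a factor of $X_A$ if and only if $G_A$ has a submodule admissible for $B$.
\end{theorem}
\begin{proof}
Necessity is Lemma~\ref{lem:nec}, and the case $\lambda=1$ is trivial. So let $\lambda>1$ and let $H$ be admissible. Put $K=\ker(H\to G_B)$ and $Q=G_A/H$. These are the dimension modules of integer matrices $M_K$ and $M_Q$, which we take to have size at least $1$. Since $A$ is primitive and $\lambda$ is an eigenvalue of $B$, the eigenvalues of $M_K$ and $M_Q$ have modulus less than $\lambda$. Fix $r\in(1/\lambda,1)$ such that they have modulus less than $1/r$. Then $d_K$ and $d_Q$ are units of $\Lambda$.

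Write
\[
d_K=\prod_{n\ge1}(1-t^n)^{k_n},\qquad d_Q=\prod_{n\ge1}(1-t^n)^{q_n},
\]
with integer exponents. By M\"obius inversion $nk_n=\sum_{m|n}\mu(n/m)\tr_mK$, and similarly for $q_n$. So $\sum(|k_n|+|q_n|)r^n<\infty$, and both products converge in $\Lambda$. Moreover,
\begin{equation}\label{eq:exponents}
b_n+k_n+q_n\ge0,\qquad\text{and}\qquad k_n=q_n=0\ \text{ if }\tr B^n=0 .
\end{equation}
The sum on the left is the number of orbits of length $n$ in $X_A$. The second statement follows from Definition~\ref{def:adm}(b), because $\tr B^n=0$ implies $\tr B^m=0$ for all $m|n$.

\medskip
\textbf{Stage 1}. We choose the frames.

If $B$ has $s$ vertices, let $O_0$ consist of $2s$ periodic orbits, each of which visits every vertex. Apply Lemma~\ref{lem:room} with $c_n=|k_n|+|q_n|+1$, and work in the presentation it gives. Choose a frame $F_*$ such that the ranks of $K_{F_*}$ and $Q_{F_*}$ are at least the sizes of $M_K$ and $M_Q$.

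Fix a vertex $z$ of $D$. Choose distinct paths $\xi_{*,T}$ of equal length from $*$ to $z$, one for each $T$ of $F_*$. Choose distinct paths $\eta_{*,S}$ of equal length from $z$ to $*$, one for each $S$ of $F_*$. We obtain them by attaching loops of $D$ to shortest paths, so each of them visits $*$ only once. There is $n_*$ such that, for all $T,S$ and all $n\ge n_*$, at least $r^{-n}$ loops of length $n$ have the form
\begin{equation}\label{eq:loops}
\xi_{*,T}\,w\,\eta_{*,S},\qquad w\text{ a loop of $D$ at }z .
\end{equation}

We claim that there are a finite set $O\supset O_0$ of periodic orbits in $Z$ and twisted frames $(F_\gamma,\Pi_\gamma)$, $\gamma\in O$, such that the pair
\[
(\delta_K,\delta_Q)=(d_K,d_Q)\prod_{\gamma\in O}\chi_{F_\gamma}(t^{|\gamma|})^{-1}
\]
satisfies
\begin{equation}\label{eq:delta}
\|1-\delta_K\|+\|1-\delta_Q\|<\min\bigl(r^{n_*},\,1/C(F_*,F_*)\bigr).
\end{equation}
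Truncate the products for $d_K$ and $d_Q$ far out. For each remaining $n$ with $(k_n,q_n)\ne(0,0)$, put $j=\max(0,-k_n-q_n)$. By \eqref{eq:exponents}, $Z$ contains $j$ distinct orbits of length $n$. Assign the factor $((1-t^n)^{-1},1)$ to each of them. Again by \eqref{eq:exponents}, $Z$ contains an orbit whose length divides $n$. Assign the factor $((1-t^n)^{k_n+j},(1-t^n)^{q_n})$ to it.

Let $O$ consist of $O_0$ and the orbits just used. The product of the factors assigned to $\gamma\in O$ has the form in Lemma~\ref{lem:twist}, with $t^{|\gamma|}$ in place of $t$. Approximating each such product closely enough proves the claim.

\medskip
\textbf{Stage 2}. We mark the vertices that will carry these frames.

For each $\gamma\in O$, Lemma~\ref{lem:room}(3) gives two points that avoid $*$. One is left asymptotic to $\gamma$ and eventually stays in $D$. The other comes from $D$ and is right asymptotic to $\gamma$. Disjoint subshifts have no long word in common. So, for large $\ell$, no $\ell$-block of an orbit $\gamma\in O$ occurs in $X_D$, in a loop \eqref{eq:loops}, or in one of the two points attached to another orbit of $O$. For large $\ell$ the $|\gamma|$ blocks of length $\ell$ along $\gamma$ are also distinct.

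Fix such an $\ell$, and perform $\ell$ rounds of complete out-splitting of all vertices other than $*$. In the new graph, the vertex occupied by a point records its next $\ell$ edges, cut off at the first arrival at $*$. The subgraph $D$ becomes its higher block presentation $D'$, and each $\gamma\in O$ becomes a simple cycle. Choose one vertex $v_\gamma$ on each of these cycles. We call $*$ and the $v_\gamma$ \emph{marked}, and we write $F_i$ for the frame chosen for the marked vertex $i$. From now on $B$ denotes the new graph.

Each $v_\gamma$ is a path in the original graph. The edge matrices of the splittings identify $\coker(I-tB)$ with the original module, and they send the unit vector of $v_\gamma$ to that of the last vertex of this path. The division matrices do the same for the transposed matrices and the first vertex. Using $O_0$, we choose the $v_\gamma$ so that every original vertex occurs both as a first vertex and as a last vertex. Then:
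\begin{itemize}
\item[(G)] The unit vectors of the marked vertices generate both $\coker(I-tB)$ and $\coker(I-tB^{\mathsf T})$.
\end{itemize}

An \emph{excursion} is a path of positive length between marked vertices with no marked interior vertex. By the choice of $\ell$, the cycles $\gamma$ and the loops \eqref{eq:loops} are excursions, and $D'$ has no marked vertex. Cut the two points attached to $\gamma$ at the last and the first visit to $v_\gamma$ respectively. This gives paths from $i=v_\gamma$ to $D'$ and from $D'$ to $i$ that meet no further marked vertex. Extend them within $D'$ to distinct paths $\xi_{i,T}$ of equal length and distinct paths $\eta_{i,S}$ of equal length, indexed by the two families of $F_i$.

An excursion from $i$ to $j$ has \emph{type} $(T,S)$ if it begins with $\xi_{i,T}$ and ends with $\eta_{j,S}$. At $*$ these conditions are read in the graph of Stage 1. If the excursion begins with none of the $\xi_{i,T}$, we use a fixed default $T$ of $F_i$, and likewise for $S$. Since $D'$ is primitive with spectral radius greater than $1/r$, we have:
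\begin{itemize}
\item[(E)] For all marked $i,j$ and all large $n$, there are at least $r^{-n}$ excursions of length $n$ from $i$ to $j$ of each type. If $i=j=*$, this holds for all $n\ge n_*$.
\end{itemize}

\medskip
\textbf{Stage 3}. We build a first extension of $X_B$.

Put $N_\gamma=\Pi_\gamma$ for the cycles $\gamma\in O$. For every other excursion $w$ put $N_w=TS$, where $(T,S)$ is its type. We regard these as square matrices indexed by $F=\bigsqcup_iF_i$.

Let $U$ be the restriction of $B$ to the unmarked vertices. Fix $a$ larger than the lengths of all $\xi_{i,T}$, $\eta_{j,S}$ and $\gamma\in O$. A path of length $a$ whose only marked vertex is its first determines a vector $T$, by the rule for types. Let $E$ be the matrix whose column at an unmarked vertex $u$ is the sum of these vectors over all such paths ending at $u$. Symmetrically, let the row of $E'$ at $u$ be the sum of the vectors $S$ over the paths of length $a$ from $u$ whose only marked vertex is the last. Then $EU^jE'=\sum_{|w|=2a+j}N_w$ for $j\ge0$. For $c\ge a$ define
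\begin{equation}\label{eq:Ac}
\mathsf A_c=\begin{pmatrix}\sum_{|w|<a+c}t^{|w|}N_w&t^cEU^{c-a}\\ t^aE'&tU\end{pmatrix},
\end{equation}
with rows and columns indexed by $F$ and by the unmarked vertices. Direct multiplication gives
\begin{equation}\label{eq:rowop}
I-\mathsf A_c=\begin{pmatrix}I&t^aE\sum_{j=0}^{c-a-1}(tU)^j\\0&I\end{pmatrix}(I-\mathsf A_a).
\end{equation}

Give each unmarked vertex the one point frame, so that all the pieces of \eqref{eq:Ac} are morphisms. In adapted bases, grouped in the order $Q$, $B$, $K$, the matrix $I-\mathsf A_a$ is then block upper triangular, with diagonal blocks $\mathsf M_Q^0$, $\mathsf M_B$, $\mathsf M_K^0$.

Among these morphisms, only the $\Pi_\gamma$ contribute to the outer diagonal blocks. So these blocks are the identity on the coordinates of $F_*$, and
\[
\det\mathsf M_K^0=d_K/\delta_K,\qquad \det\mathsf M_Q^0=d_Q/\delta_Q .
\]
The middle block $\mathsf M_B$ is what $I-\mathsf A_a$ would be if all frames were points. The computation \eqref{eq:rowop} and its transpose give
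\[
\mathsf M_B=\begin{pmatrix}I&\mathsf L\\0&I\end{pmatrix}(I-tB)\begin{pmatrix}I&0\\ \mathsf L'&I\end{pmatrix}
\]
for some polynomial matrices $\mathsf L,\mathsf L'$. The right factor fixes the marked unit row vectors, and the left factor fixes the marked unit column vectors. So $\coker\mathsf M_B\cong G_B$, and (G) holds with $\mathsf M_B$ in place of $I-tB$.

\medskip
\textbf{Stage 4}. We correct the module, for the moment without regard to signs.

Call a matrix \emph{allowed} if it is supported on $F\times F$ and, in adapted bases, is block upper triangular with zero middle block. Equivalently, each coefficient of its $F_i\times F_j$ block maps $H_{F_i}$ into $K_{F_j}$. Let $P_*$ be the allowed matrix with $1-\delta_K$ at one diagonal position of $K_{F_*}$, with $1-\delta_Q$ at one diagonal position of $Q_{F_*}$, and with zeros elsewhere. We claim that there are allowed polynomial matrices $P$, arbitrarily close to $P_*$, such that
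\begin{equation}\label{eq:module}
\coker(I-\mathsf A_a-P)\cong G_A .
\end{equation}

We choose the diagonal blocks first. The $K$ block of $I-\mathsf A_a-P_*$ has determinant $d_K$. After padding $M_K$ with zeros, this block equals $W(I-tM_K)$ with $W$ of determinant $1$ over $\Lambda$. Replace $W$ by a nearby polynomial matrix of determinant $1$, using Lemma~\ref{lem:dense}. We get a polynomial matrix $\mathsf M_K$, as close to the block as we like, with cokernel $K$ and determinant $d_K$. Choose $\mathsf M_Q$ in the same way. The outer diagonal blocks of $P$ are $\mathsf M_Q^0-\mathsf M_Q$ and $\mathsf M_K^0-\mathsf M_K$.

For the remaining blocks we use two remarks. First, if a module has a submodule $\coker M'$ with quotient $\coker M''$, then by lifting generators we see that it is isomorphic to
\[
\coker\begin{pmatrix}M''&J\\0&M'\end{pmatrix}
\]
for some $J$ over $R$. Adding $M''J_1+J_2M'$ to $J$ does not change the isomorphism class. In particular, the entries of $J$ may be changed by multiples of $\det M'$ or of $\det M''$.

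Second, if $d$ is $d_K$ or $d_Q$, then every $f\in R$ is congruent modulo $d$ to polynomials of arbitrarily small norm. Indeed, take $f(1-dg)$, where $g$ is a long truncation of the series $1/d$.

Apply the first remark to $K\subset H$, with $M''=\mathsf M_B$ and $M'=\mathsf M_K$. Let $J_0$ be the corresponding block of $I-\mathsf A_a$. By (G) for columns, we can add some $\mathsf M_BJ_1$ to $J$ so that $J_0-J$ vanishes in the unmarked rows. By the second remark we can then make its other entries small polynomials. Take $J_0-J$ as this block of $P$. The lower right $2\times2$ block $\mathsf M_H$ of $I-\mathsf A_a-P$ now has cokernel $H$.

By (G) for rows, $\coker\mathsf M_H$ is generated by the unit vectors that do not belong to unmarked vertices. Apply the first remark to $H\subset G_A$, with $M''=\mathsf M_Q$ and $M'=\mathsf M_H$, and again let $J_0$ be the corresponding block of $I-\mathsf A_a$. Adding some $J_2\mathsf M_H$ to $J$ makes $J_0-J$ vanish in the unmarked columns. Reducing modulo $d_Q$ makes its other entries small polynomials. Take $J_0-J$ as the rest of $P$. This proves \eqref{eq:module}.

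\medskip
\textbf{Stage 5}. We realize the correction by a factor code.

Let $P_{ij}$ be the $F_i\times F_j$ block of $P$, and let $P_{ij,n}$ be its coefficient of $t^n$. We take $P$ so close to $P_*$ that, for all marked $i,j$,
\begin{itemize}
\item $\|P_{ij}\|<1/C(F_i,F_j)$;
\item $P_{ij,n}=0$ unless the bound in (E) holds for $i,j,n$, with the cycles $\gamma\in O$ left out of the count.
\end{itemize}
For $i=j=*$ this is possible by \eqref{eq:delta}. For the other blocks it is possible because $P_*$ vanishes there.

By Lemma~\ref{lem:moves}, $P_{ij,n}$ is a sum of at most $r^{-n}$ moves. By (E) we can give each of these moves $N-TS$ its own excursion $w\notin O$ from $i$ to $j$, of length $n$ and type $(T,S)$. Replace $N_w=TS$ by $N$. Choose $c\ge a$ with $a+c>\deg P$. Then $\mathsf A_c+P$ is the matrix \eqref{eq:Ac} formed with the new morphisms $N_w$ and the old $E,E'$. In particular, in the standard bases its entries lie in $t\Z_+[t]$. The unmarked rows of $P$ are zero, so \eqref{eq:rowop} and \eqref{eq:module} give
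\[
\coker(I-\mathsf A_c-P)\cong G_A .
\]

Each monomial of $\mathsf A_c+P$ comes from a path of $B$ of the same length. This defines a homomorphism from the graph of $\mathsf A_c+P$ to $B$. Under it, an excursion $w$ from $i$ to $j$ has exactly $N_w(u,v)$ lifts from $u\in F_i$ to $v\in F_j$.

Long excursions still carry the matrices $TS$, and both families of each frame are covers. So (E) shows that any two vertices of $F$ are joined by paths of all large lengths. Thus $F$ lies in a single primitive component $A'$ of the graph. A cycle that avoids $F$ is a cycle of $U$. Repeated many times, it lies inside a long excursion, so it also belongs to $A'$. The other components therefore have no cycles and do not affect the cokernel. Hence $G_{A'}\cong G_A$.

Every path of $B$ lies in a concatenation $w_1\cdots w_m$ of excursions. The product $N_{w_1}\cdots N_{w_m}$ is a morphism and hence is nonzero, so this concatenation lifts to $A'$. Therefore the homomorphism gives a factor code from $X_{A'}$ onto $X_B$. By Theorem~\ref{thm:ashley}, $X_{A'}$ is a factor of $X_A$, and the composition is the required code.
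\end{proof}

If $\tr B>0$, then condition (b) of Definition~\ref{def:adm} is empty. This gives the positive half of the answer to the conjecture.

\begin{corollary}\label{cor:fixed}
Let $A,B$ be primitive with the same spectral radius, and suppose that $X_B$ has a fixed point. Then $X_B$ is a factor of $X_A$ if and only if $G_B$ is a quotient of a closed submodule of $G_A$.
\end{corollary}

For the matrices of Theorem~\ref{thm:example}, it follows that $X_{B^n}$ is a factor of $X_{A^n}$ for every $n\ge2$, although not for $n=1$.

\section{Decidability of the factor problem}\label{sec:decide}

The following standard reduction extends Theorem~\ref{thm:main} from mixing SFTs to irreducible SFTs.

\begin{lemma}\label{lem:period}
Let $X,Y$ be irreducible SFTs with periods $m,m'$, and let $X_0,Y_0$ be sets of their cyclic decompositions. Then $Y$ is a factor of $X$ if and only if $m'$ divides $m$ and the mixing SFT $(Y_0,\sigma^m)$ is a factor of the mixing SFT $(X_0,\sigma^m)$.
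\end{lemma}
\begin{proof}
Let $\pi:X\to Y$ be a factor code. Periodic points show that $m'|m$. The set $\pi(X_0)$ is mixing under $\sigma^m$, so after composing $\pi$ with a power of $\sigma$ it lies in $Y_0$. Finitely many of its translates cover $Y$, so it has full entropy and equals $Y_0$. Conversely, a factor code on $X_0$ extends to $X$ by $\pi(\sigma^ix)=\sigma^i\pi(x)$.
\end{proof}

If the nonzero eigenvalues of $A$ are simple, then $G_A$ has only finitely many closed submodules. In general it may have infinitely many, even up to isomorphism. We deal with this by a local-to-global argument.

\begin{theorem}\label{thm:decide}
There is an algorithm that decides, given irreducible SFTs $X$ and $Y$, whether $Y$ is a factor of $X$.
\end{theorem}
\begin{proof}
Entropies can be compared, and the periodic point condition can be checked. By Theorem~\ref{thm:boyle}, Lemma~\ref{lem:period} and Theorem~\ref{thm:main}, it remains to decide whether $G_A$ has a submodule $H$ admissible for $B$, where $A,B$ are primitive.

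Put $V=G_A\otimes\Q$ and $W=G_B\otimes\Q$. We can list the finitely many isomorphism types of $\Q[\theta]$-modules $E$ that embed in $V$ and map onto $W$. Condition (b) of Definition~\ref{def:adm} involves finitely many $n$ and depends only on the type of $H\otimes\Q$. So we fix $E$, and we must decide whether there are an injective homomorphism $\iota:E\to V$ and a surjective homomorphism $\rho:E\to W$ with
\begin{equation}\label{eq:solution}
\rho(\iota^{-1}G_A)=G_B .
\end{equation}
A \emph{local solution} at a prime $p$ is such a pair over $\Q_p$, with $G_A\otimes\Z_p$ and $G_B\otimes\Z_p$ in \eqref{eq:solution}. A rational pair is a solution if and only if it is a local solution at every $p$.

\medskip
\textbf{Stage 1}. We describe the local solutions.

Split $V\otimes\Q_p=V^0\oplus V^1$, where the eigenvalues of $\theta$ are $p$-adic nonunits on $V^0$ and units on $V^1$. Then $G_A\otimes\Z_p$ is the sum of $V^0$ and a lattice in $V^1$. The same holds for $B$, and homomorphisms respect these splittings. The preimage of a lattice under an injection, and its image under a surjection, are locally constant functions of the map. So the local solutions form an open set.

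This set is also first-order definable. Indeed, let $n$ be the size of $A$. Then $x\in G_A\otimes\Z_p$ if and only if $g(\theta)x$ lies in the image of $\Z_p^n$ for some monic $g$ of degree $n$ whose other coefficients lie in $p\Z_p$. The reason is that some such $g(\theta)$ vanishes on $V^0$, while all of them are automorphisms of the lattice in $V^1$.

By the Jordan--Chevalley decomposition, each primary component of $V$, $E$ or $W$ is a vector space over a number field $\mathbb F$ with a nilpotent operator. The homomorphisms are the $\mathbb F$-linear maps that commute with these operators. Choose Jordan bases, with the blocks in decreasing order of size.

Every prime $p$ beyond a computable bound is \emph{good} in the following sense: it is unramified in the fields $\mathbb F$, and $G_A\otimes\Z_p$ and $G_B\otimes\Z_p$ are the spans of the Jordan bases over the rings $\mathcal O_{\mathbb F}\otimes\Z_p$. At a good prime, every integral pair that remains injective and surjective modulo $p$ is a local solution.

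\medskip
\textbf{Stage 2}. We reduce the global problem to a condition on certain minors.

On a primary component, $\iota$ is injective if and only if it is injective on the kernel of the nilpotent operator. The matrix of this restriction has one row for each Jordan block of $E$. Row $c$ has free entries in its first $h_c$ places and zeros elsewhere, where $h_c$ is the number of blocks of $V$ at least as large as block $c$ of $E$. The numbers $h_c$ are nondecreasing, and $h_c\ge c$. The free entries are part of a linear coordinate system on the space of all homomorphisms.

For each $c$ with $h_c=c$, record the leading $c\times c$ minor, which is nonzero when $\iota$ is injective. Do the same for the transpose of $\rho$, and for every primary component. This defines a map $\tau$ from the variety of pairs $(\iota,\rho)$ to a torus $\mathbb T$, where $\mathbb T(\Q)$ is a product of groups $\mathbb F^\times$. Let $\Omega_p\subset\mathbb T(\Q_p)$ be the image of the set of local solutions.

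We claim that a solution exists if and only if some $\omega\in\mathbb T(\Q)$ lies in every $\Omega_p$. Necessity is clear. For sufficiency, build a point of $\tau^{-1}(\omega)$ one row at a time. Given the earlier rows, which are independent, row $c$ ranges over an affine hyperplane if $h_c=c$. Otherwise it ranges over the complement of a linear subspace of codimension $h_c-c+1\ge2$. The remaining coordinates are unconstrained.

Affine spaces and such complements satisfy strong approximation, by the Chinese remainder theorem. That is, their rational points are dense in their points over the finite adeles $\mathbb A_f$. Each projection in our tower is a locally trivial bundle and is onto on integral points at almost all primes, so it is open on adelic points. Choosing a rational point first in the base and then in the fiber, we see by induction that $\tau^{-1}(\omega)$ satisfies strong approximation. By Stage 1, its adelic points that are local solutions at every prime form a nonempty open set. This set contains a rational point, and the claim follows.

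\medskip
\textbf{Stage 3}. We reduce this condition to one in a finite group.

Multiplying the $c$-th Jordan block of $V$ by a scalar multiplies the recorded minors of $\iota$ of order at least $c$ by that scalar. The same holds for $W$ and $\rho$. Such scalings preserve $G_A\otimes\Z_p$ and $G_B\otimes\Z_p$ if the scalars are close to $1$, and at a good prime it is enough that they be units. So $\Omega_p$ is invariant under a congruence subgroup $\mathcal U_p$ of the units of $\mathbb T(\Q_p)$. At good primes we take all the units, and then $\mathcal U_p\subset\Omega_p$. At each other prime, Theorem~\ref{thm:ax} lets us find $\mathcal U_p$ by trying one congruence level after another.

The group
\[
\Cl=\mathbb T(\mathbb A_f)\Big/\Bigl(\mathbb T(\Q)\prod_p\mathcal U_p\Bigr)
\]
is a product of ray class groups. It is finite, of order $e$ say, and both it and the corresponding class fields can be computed \cite{Co}. Let $\Cl_p$ be the image of $\Omega_p$ in $\Cl$. We can compute $\Cl_p$ by asking which of the finitely many cosets of $\mathcal U_p\mathbb T(\Q_p)^e$ meet $\Omega_p$. By Stage 2, a solution exists if and only if
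\begin{equation}\label{eq:class}
\prod_pg_p=1\quad\text{for some }g_p\in\Cl_p,\text{ almost all equal to }1 .
\end{equation}

\medskip
\textbf{Stage 4}. It remains to decide \eqref{eq:class}.

At a good prime $p$, the local problem splits into one problem for each primary component and each prime $\mathfrak p$ of its field above $p$. This problem depends only on the sizes of the Jordan blocks and on the unramified extension $\mathbb F_{\mathfrak p}$ of $\Q_p$. Fix a component, a degree $f$ and a vector of residues modulo $e$. The statement that this vector gives the valuations of the minors of some solution over the unramified extension of degree $f$ is a first-order sentence about $\Q_p$, and it is the same sentence for all $p$.

The set $\Cl_p$ is determined by the truth values of these finitely many sentences, together with the residue degrees and ray classes of the primes above $p$. The truth values are Frobenian by Theorem~\ref{thm:ax}, and the degrees and ray classes are Frobenian by class field theory. So $p\mapsto\Cl_p$ is Frobenian, with a bound $p_0$ beyond which all primes are good.

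By the Chebotarev theorem, each value of $\Cl_p$ with $p>p_0$ occurs for infinitely many $p$. Each such value contains $1$. Hence the possible products $\prod_{p>p_0}g_p$ form exactly the subgroup generated by these sets, and we compute this subgroup from one prime in each Frobenius class. Then \eqref{eq:class} holds if and only if this subgroup meets the finite set $\prod_{p\le p_0}\Cl_p$.
\end{proof}

We have no useful bound on the running time of this algorithm. Our results also leave open the equal entropy factor problem for sofic shifts. That case is a natural next step, since the finite-to-one code in the decomposition of \cite{Yoo} can have a strictly sofic domain even when both given shifts are of finite type.

\end{document}
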